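\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Vb}{\overline{\mathbf{V}}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\Sup}{\mathcal{S}}
\newcommand{\Vor}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title[Breakdown and confinement for the Euler equations]{The relativistic and classical Euler equations: Breakdown for large data and confinement of global solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

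\begin{abstract}
We study smooth solutions to the relativistic and to the classical compressible Euler equations in three space dimensions whose data agree with a constant state outside a compact set. The data can be large, rotational, and non-isentropic, and genuine nonlinearity is assumed only at the constant state. We prove that in a global solution, the edge of the disturbance moves strictly slower than sound at every time. This yields finite-time breakdown under a non-cancellation condition near the edge that restricts neither the size nor the sign of the data. We also prove that a global solution with bounded third derivatives never leaves the convex hull of its initial support, and that it is constant if it is irrotational and isentropic. The proofs separate the wave part of the flow from the transport part, and they show that a sound front which does not form a shock must acquire infinite energy.
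\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:INTRO}

The relativistic Euler equations and their classical counterpart are the basic models of a compressible perfect fluid. An old question about them is whether a fluid at rest that is disturbed in a bounded region can remain smooth forever. For small irrotational disturbances of a classical fluid, the answer is now known to be no \cite{KWYY}. For large ones, the known results require a favorable sign, typically a compression at the leading edge, or they concern data close to special profiles. The difficulty is that a leading rarefaction does not steepen, while the flow behind it can be arbitrarily complicated. In this article, we obtain results that require no control of that flow. See Theorem~\ref{T:ROUGH} for a summary and Sect.\,\ref{S:RESULTS} for the precise statements.

We take some terminology and two relativistic vorticity equations from the work of Disconzi and Speck \cite{DS}; see \cite{LS1,Sp2} for the classical case. They split the flow into a \emph{transport part}, made of the vorticity and entropy, and a \emph{wave part}, in which all derivative-quadratic terms are null forms except for a Riccati-type term contained in the acoustical wave operator. They used the splitting to gain a derivative for the transport part. We do not need that gain. We use a similar, qualitative distinction to determine how the \emph{support} of a disturbance can move. The transport part cannot advance the edge of the support. The wave part accelerates the edge toward the speed of sound, and then the Riccati-type term takes over. Our main observation is the following:
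\begin{quote}
A sound front that does not form a shock is a pure rarefaction, and the energy in such a front grows like $\log t$. Since the total energy is conserved, a global solution cannot have a sound front at all.
\end{quote}

\subsection{Rough statement of the results}\label{SS:ROUGH}

\begin{theorem}[Breakdown and confinement (rough version)]\label{T:ROUGH}
Consider smooth data, of any size, that agree outside a ball with a genuinely nonlinear constant state.
\begin{enumerate}
\item If the solution is global, then the radius of its disturbance grows strictly slower than the speed of sound at every time.
\item The solution breaks down in finite time unless, near the edge, the half-space integrals of the outgoing part of the data cancel to second order.
\item If the solution is global and its third derivatives stay bounded, then the disturbance never leaves the convex hull of its initial support. If it is also irrotational and isentropic, then it is constant.
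\end{enumerate}
\end{theorem}

For example, (2) shows that every smooth region of low pressure, released from rest in an isentropic fluid, leads to breakdown, whatever its depth and shape.

The confined solutions in (3) do exist. Any state with zero velocity, constant pressure, and variable entropy is one. For a moving example in the classical case, take a small multiple $(w,\pi)$ of Gavrilov's compactly supported steady incompressible flow \cite{Ga}, which satisfies $w\cdot\nabla\pi=0$. The isentropic flow with pressure $\bar p+\pi$, corresponding density $n$, and velocity $n^{-1/2}w$ is then steady. Genuine nonlinearity cannot be dropped, since irrotational stiff fluids obey a linear wave equation. For global smooth solutions arising from other classes of data, see \cite{Yu,ASY}.

We do \emph{not} prove that every non-constant irrotational isentropic solution breaks down in finite time. We prove that it either does so or has unbounded higher derivatives as $t\to\infty$. We exclude the second alternative under the condition in (2) and in spherical symmetry; Remark~\ref{R:LEFT} describes the case that remains. We also do not identify the first singularity, which for large data need not occur near the edge.

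\subsection{Connections to the study of shock waves}\label{SS:CONNECTIONS}

John \cite{Jo} proved that all non-trivial compactly supported solutions of certain model equations, such as $\Box\phi=(\partial_t\phi)^2$, blow up. His proof uses the sign of the nonlinearity. Sideris \cite{Si} found a related convexity in the classical Euler equations. He proved breakdown for data with large outgoing momentum, and for data that are compressed and outgoing on average near their edge. See \cite{GT,PS} for relativistic results of this type.

For small data, Alinhac \cite{Al} followed solutions of quasilinear wave equations up to the first singularity. Christodoulou \cite{Ch} described the maximal development of a relativistic fluid in an exterior region, and gave sign conditions for the formation of shocks there; see also \cite{CM,Sp1,HKSW}. Open sets of shock-forming flows with vorticity and entropy were constructed in \cite{LS2,BSV}. The closest work to ours is that of Klainerman, Wang, Yang, and Yu \cite{KWYY}, who showed that shocks are inevitable for small irrotational data. For small data, the Friedlander radiation field is computed from the data and shows where the compression is. No such computation is available for large data. We replace it with three ingredients.

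\begin{enumerate}
\item (\textbf{Wave and transport parts at the edge}). The fluid is at rest at the edge of the support, so the transport part cannot move it. Away from the transport part, H\"ormander's unique continuation theorem applies. This gives barriers for the edge; see Sect.\,\ref{S:EDGE}.
\item (\textbf{Energy of a rarefaction front}). Smooth data are small in a thin shell at their edge, so the exterior theory of \cite{Ch,CM,Sp1} applies there. If no shock forms, then the profile obeys H\"ormander's asymptotic Burgers equation \cite{Ho2} for all times. Conservation of energy forces this profile to vanish; see Sect.\,\ref{S:WAVEZONE}. We have not found this use of the energy in the literature.
\item (\textbf{Continuation from null infinity}). A vanishing profile forces the solution to vanish near infinity; see Sect.\,\ref{S:INFINITY}. For linear waves, results of this kind go back to Friedlander \cite{Fr}; see also \cite{ASS}. The weight that we use at infinity is modeled on that of Ionescu and Klainerman \cite{IK}.
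\end{enumerate}
The use of an averaged Riemann invariant in part (2) of Theorem~\ref{T:ROUGH} is inspired by \cite{Si}. Beyond the standard theory of symmetric hyperbolic systems, we quote two results, Theorems~\ref{T:HORMANDER} and~\ref{T:LIFESPAN}.

\section{The Euler equations, the acoustical metric, and the edge of a disturbance}\label{S:BACKGROUND}

\subsection{Notation and conventions}
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. Smooth means $C^\infty$. We write $r=|x|$, $\omega=x/r$, $\Omega_k=(x\times\nabla)_k$, and $\Delta_\omega=\sum_k\Omega_k^2$. If $Y$ is a family of vectorfields, then $|Y^{\le j}f|$ is the sum of the absolute values of all derivatives of $f$ of order at most $j$ with respect to that family. Constants can depend on the solution unless we say otherwise.

\subsection{The fluid variables and the equations}
The unknown is $\V=(n,v,s)$, where $n>0$ is the density (the proper number density in the relativistic case), $v$ is the velocity, and $s$ is the entropy per particle. The equation of state is a smooth function $\rho(n,s)>0$ on $(0,\infty)\times\RR$, the internal or proper energy density. The enthalpy and pressure are $H=\partial_n\rho$ and $p=nH-\rho$. We assume that $p\ge0$ and $\partial_nH>0$.

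Let $x^0$ denote time. The classical equations are
\begin{equation}\label{E:CLASSICAL}
Bn+n\operatorname{div}v=0,\qquad nBv+\nabla p=0,\qquad Bs=0,\qquad B:=\partial_{x^0}+v\cdot\nabla,
\end{equation}
with sound speed $c^2=n\partial_nH$. The relativistic equations are
\begin{equation}\label{E:RELATIVISTIC}
\partial_\alpha(nu^\alpha)=0,\qquad \partial_\alpha\big(nHu^\alpha u^\beta+p\,\mathbf m^{\alpha\beta}\big)=0,\qquad u^\alpha\partial_\alpha s=0,
\end{equation}
where $\mathbf m$ is the Minkowski metric, $|v|<1$, and $u=(1-|v|^2)^{-1/2}(1,v)$. Here $c^2=n\partial_nH/H$, and we assume that $c\le1$. The vorticity is $\varpi=\operatorname{curl}v$ for \eqref{E:CLASSICAL} and $\varpi^\alpha=-\epsilon^{\alpha\beta\gamma\delta}u_\beta\partial_\gamma(Hu_\delta)$ for \eqref{E:RELATIVISTIC}.

We fix a constant state $\Vb=(\bar n,0,\bar s)$ and use bars for values at $\Vb$. \textbf{We assume throughout that $\Vb$ is genuinely nonlinear}, that is, that at $\Vb$,
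\begin{equation}\label{E:GNL}
c+n\partial_nc\neq0\ \text{ for \eqref{E:CLASSICAL}},\qquad (1-c^2)c+n\partial_nc\ne0\ \text{ for \eqref{E:RELATIVISTIC}}.
\end{equation}
Polytropic gases, and relativistic fluids with $p=K\rho$ and $0<K<1$, satisfy all of these assumptions.

From now on we use $t:=\bar c\,x^0$ as the time coordinate, so that sound travels at unit speed in the state $\Vb$. We set $\partial_+=\partial_t+\partial_r$. Both systems are invariant under translations and under the dilations $(t,x)\mapsto(\lambda t,\lambda x)$.

\subsection{The edge of a disturbance}

\begin{definition}[Global solutions and their edges]
A \emph{global solution} is a smooth solution on $[0,\infty)\times\RR^3$ that equals $\Vb$ outside a compact set at $t=0$. Data \emph{break down in finite time} if they do not launch a global solution. For a global solution, we set
\begin{align*}
\Sup_t&:=\operatorname{supp}\big(\V(t)-\Vb\big), & \Rad(t)&:=\max_{\Sup_t}|x|,\\
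\Vor_t&:=\operatorname{supp}\big(s(t)-\bar s,\ \varpi(t)\big), & k(t)&:=\max_{\Vor_t}|x|,
\end{align*}
with $\max_\emptyset=0$. The solution is \emph{irrotational and isentropic} if $\Vor_0=\emptyset$.
\end{definition}

We use the domain of dependence property in its usual form. Two $C^1$ solutions that agree outside a closed surface continue to agree outside it, provided that the surface moves outward at least as fast as the characteristics of one of them. The same holds backward in time. In particular, $\Vor_t\subset\Sup_t$, and for a non-constant global solution, $\Rad$ is positive and $1$-Lipschitz. Thus $t-\Rad(t)$ is non-decreasing, and we can define
\begin{equation}\label{E:TAUSTAR}
\tau_*:=\lim_{t\to\infty}\big(t-\Rad(t)\big)\in(-\infty,\infty].
\end{equation}
This is the retarded time of the first signal that reaches infinity.

\subsection{The transport part and the wave part}

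\begin{lemma}[The transport part]\label{L:TRANSPORT}
The particle flow maps $\Vor_t$ onto $\Vor_{t'}$ for all $t,t'\ge0$.
\end{lemma}

\begin{proof}
The entropy is constant along particle paths. In an open set of particles with $s=\bar s$, the vorticity obeys a linear homogeneous ODE along each path. This is Helmholtz's equation for \eqref{E:CLASSICAL}, and it is the transport equation for $\varpi$ in \cite[Theorem 3.1]{DS} for \eqref{E:RELATIVISTIC}. Hence the complement of $\Vor_t$ is invariant in both time directions.
\end{proof}

\begin{definition}[The potential one-form and the acoustical metric]
For \eqref{E:CLASSICAL} and \eqref{E:RELATIVISTIC} respectively, we set
\[
\Psi:=v_i\,dx^i-\big(\tfrac12|v|^2+H-\bar H\big)dx^0,\qquad \Psi:=Hu_\alpha\,dx^\alpha+\bar H\,dx^0,
\]
and we let $g^{-1}$ be the multiple of
\[
-B\otimes B+c^2\textstyle\sum_i\partial_i\otimes\partial_i,\qquad c^2\mathbf m^{-1}+(c^2-1)u\otimes u
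\]
with $g^{-1}(dt,dt)=-1$. Components now refer to the coordinates $(t,x)$. At $\Vb$, the metric $g$ equals $\bar g=\operatorname{diag}(-1,1,1,1)$. We write $\Box=-\partial_t^2+\Delta$ and $h^{\alpha\beta}=g^{\alpha\beta}-\bar g^{\alpha\beta}$, so that $h^{00}=0$.
\end{definition}

Among states near $\Vb$ with $s=\bar s$, the components of $\Psi$ are coordinates. We regard $g$ and $h$ as functions of $\Psi$.

\begin{lemma}[The wave part]\label{L:WAVE}
Outside $\bigcup_t\{t\}\times\Vor_t$, the one-form $\Psi$ is closed, and any local potential $\phi$ with $d\phi=\Psi$ satisfies
\begin{equation}\label{E:WAVE}
\Box\phi+h^{\alpha\beta}(\Psi)\partial_\alpha\partial_\beta\phi=0.
\end{equation}
There is a constant $\kappa\ne0$ such that for all $\omega\in\mathbb S^2$, with $\ell=(1,-\omega)$,
\begin{equation}\label{E:KAPPA}
h^{\alpha\beta}(a\ell)\ell_\alpha\ell_\beta=\kappa a+O(a^2).
\end{equation}
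\end{lemma}

\begin{proof}
Where $\varpi=0$ and $s=\bar s$, the momentum equation says that $d\Psi=0$; see \cite[Lemma 4.1]{DS} for \eqref{E:RELATIVISTIC}. The continuity equation then becomes \eqref{E:WAVE}. The number $\kappa$ is independent of $\omega$ by isotropy. To first order in $a$, the state $\Psi=a\ell$ has $v=\bar c\,\omega(n-\bar n)/\bar n$, with $n-\bar n$ a non-zero multiple of $a$. By \eqref{E:KAPPA}, its characteristic speed in the direction $\omega$ is $1+\kappa a/2+O(a^2)$. This speed also equals $(v\cdot\omega+c)/\bar c$, respectively $(v\cdot\omega+c)/(\bar c(1+c\,v\cdot\omega))$. Differentiating in $n$, we see that $\kappa\neq0$ is equivalent to \eqref{E:GNL}.
\end{proof}

\section{The main results}\label{S:RESULTS}

Each statement below applies to both systems and to any choice of spatial origin. The proofs are in Sect.\,\ref{S:PROOFS}.

\begin{theorem}[The edge of a global solution is subsonic]\label{T:SUBSONIC}
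For every non-constant global solution and every $t_0\ge0$, there is a $\beta<1$ such that
\[
\Rad(t)\le\Rad(t_0)+\beta(t-t_0)\qquad\text{for }t_0\le t\le t_0+1.
\]
\end{theorem}

Let $\zeta:=\bar n\bar c$ for \eqref{E:CLASSICAL} and $\zeta:=\bar n\bar H\bar c$ for \eqref{E:RELATIVISTIC}.

\begin{theorem}[Breakdown without sign or size conditions]\label{T:BREAKDOWN}
Let $\mathring\V$ be smooth data such that $\mathring\V-\Vb$ is supported in $\{r\le R\}$ and in no smaller concentric ball. For small $\eta>0$, set
\[
m(\eta):=\|\mathring\V-\Vb\|_{H^3(\{r>R-\eta\})},\qquad
I(\eta):=\sup_{\nu\in\mathbb S^2}\Big|\int_{x\cdot\nu>R-\eta}\big(\mathring p-\bar p+\zeta\,\mathring v\cdot\nu\big)\,dx\Big|.
\]
If $\limsup_{\eta\downarrow0}I(\eta)/m(\eta)^2=\infty$, then the data break down in finite time.
\end{theorem}

Note that $I$ is linear in the disturbance to leading order, and that $m(\eta)\to0$.

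\begin{corollary}[Two classes of large data]\label{C:CLASSES}
Data as in the first sentence of Theorem~\ref{T:BREAKDOWN} break down in finite time in each of the following cases.
\begin{enumerate}
\item In some shell $\{R-\eta<r<R\}$, we have $\mathring v=0$ and $\mathring s=\bar s$, and $\mathring p-\bar p$ does not change sign. The data inside the shell are arbitrary.
\item The data are isentropic and spherically symmetric.
\end{enumerate}
\end{corollary}

\begin{theorem}[Confinement of global solutions]\label{T:CONFINEMENT}
Let $\V$ be a global solution. Assume that for some integer $j\ge2$ and some $\gamma>0$,
\begin{equation}\label{E:GROWTH}
\|\nabla^j\V(t)\|_{L^\infty}\le C(1+t)^{j-2-\gamma}.
\end{equation}
This holds in particular if $\nabla^3\V$ is bounded. Then:
\begin{enumerate}
\item For all $t\geq0$, the set $\Sup_t$ lies in the convex hull of $\Sup_0$.
\item For all $t\ge0$, we have $\Rad(t)^2\le\max\{k(t)^2,\ \Rad(0)^2-t^2\}$. Thus after one sound crossing time, the edge of the disturbance is the edge of the transport part.
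\item If $\V$ is irrotational and isentropic, then $\V\equiv\Vb$.
\end{enumerate}
\end{theorem}

\begin{remark}[The remaining case]\label{R:LEFT}
The proof shows that conclusions (1)--(3) hold whenever $\tau_*=\infty$ for every origin. A global solution that violates them must therefore have $\tau_*<\infty$ for some origin. Its edge is then subsonic at all times and approaches a sound cone from the outside, and \eqref{E:GROWTH} fails for every $j$ and $\gamma$. We do not know whether such solutions exist. The model for such an edge is a hyperboloid ruled by null lines, which is the borderline case of pseudoconvexity. Without strong pseudoconvexity, unique continuation can fail for linear equations with smooth coefficients \cite{AB}.
\end{remark}

\section{Preliminary results}\label{S:PRELIM}

\begin{lemma}[Energy bound]\label{L:ENERGY}
There is a $\gamma_0>0$, depending only on $\Vb$ and the equation of state, such that every global solution satisfies
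\[
\sup_{t\ge0}\int_{\{s=\bar s,\ |\V-\Vb|\le\gamma_0\}}|\V(t)-\Vb|^2\,dx<\infty.
\]
\end{lemma}

\begin{proof}
Let $(J,E)=(n,\ \frac12n|v|^2+\rho)$ for \eqref{E:CLASSICAL} and $(J,E)=(nu^0,\ nH(u^0)^2-p)$ for \eqref{E:RELATIVISTIC}. These are conserved densities, and $E\ge0$. The density $e:=E-\bar HJ+\bar p$ vanishes at $\Vb$, so $\int e\,dx$ is finite and constant.

On $\{s\ne\bar s\}$ we have $e\ge-\bar HJ$. This set is bounded and moves with the fluid, so the integral of $J$ over it is finite and constant. Hence $\int_{\{s=\bar s\}}e\,dx$ is bounded above. It remains to show that on $\{s=\bar s\}$, the density $e$ is non-negative, and coercive near $\Vb$.

For \eqref{E:CLASSICAL}, we have $e=\frac12n|v|^2+\rho-\bar\rho-\bar H(n-\bar n)$, and $\partial_n^2\rho>0$. For \eqref{E:RELATIVISTIC}, the assumption $c\le1$ says that $n/H$ is non-decreasing in $H$. Since $dp=n\,dH$, it follows that $p-\bar p\le\frac n{2H}(H^2-\bar H^2)$, for either sign of $H-\bar H$. Therefore
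\[
e=nH(u^0)^2-\bar Hnu^0-(p-\bar p)\ge\frac n{2H}\Big\{(Hu^0-\bar H)^2+H^2\sum_i(u^i)^2\Big\}.\qedhere
\]
\end{proof}

The next result is \cite[Theorem 28.3.4]{Ho1}, specialized to real second-order operators and non-characteristic surfaces. In this case, the part of the pseudoconvexity condition that involves complex covectors is vacuous.

\begin{theorem}[H\"ormander's unique continuation theorem]\label{T:HORMANDER}
Let $P$ be a second-order operator with smooth coefficients near $z_0$, with real principal symbol $\mathsf p$ and Hamilton field $H_{\mathsf p}$. Let $f$ be smooth and real, with $f(z_0)=0$ and $\mathsf p(z_0,df)\ne0$. Assume that at $z_0$,
\[
H_{\mathsf p}^2f>0\quad\text{whenever}\quad \xi\ne0\ \text{ and }\ \mathsf p=H_{\mathsf p}f=0.
\]
Then every smooth solution of $Pw=0$ that vanishes on $\{f>0\}$ near $z_0$ vanishes in a neighborhood of $z_0$.
\end{theorem}

\section{The motion of the edge}\label{S:EDGE}

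In this section, $\V$ is a non-constant global solution.

\begin{lemma}[Contact with a timelike barrier]\label{L:CONTACT}
Let $b$ be smooth near $t_1>0$. Assume that $\Rad\le b$ near $t_1$, that $\Rad(t_1)=b(t_1)$, and that
\[
|b'(t_1)|<1,\qquad (b^2)''(t_1)<2.
\]
Then $k(t_1)=\Rad(t_1)$ and $b'(t_1)=0$.
\end{lemma}

\begin{proof}
Choose $x_1\in\Sup_{t_1}$ with $|x_1|=b(t_1)$, and suppose that $x_1\notin\Vor_{t_1}$. Near $(t_1,x_1)$, there is then a potential $\phi$ that vanishes where $f:=r-b(t)>0$. We view \eqref{E:WAVE} as a linear equation for $\phi$. Its coefficients agree with those of $\Box$ to infinite order at $(t_1,x_1)$, and $df$ is non-characteristic. Along a null line $x_1+(t-t_1)\theta$ that is tangent to $\{f=0\}$, we have $\theta\cdot\omega=b'(t_1)$, and so at $t_1$,
\[
\frac{d^2f}{dt^2}=\frac{1-(b')^2}{b}-b''=\frac{2-(b^2)''}{2b}>0.
\]
By Theorem~\ref{T:HORMANDER}, $\phi$ vanishes near $(t_1,x_1)$. This contradicts $x_1\in\Sup_{t_1}$.

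Hence $x_1\in\Vor_{t_1}$, and $k(t_1)=\Rad(t_1)$. By Lemma~\ref{L:TRANSPORT}, the particle path $x(t)$ through $(t_1,x_1)$ stays in $\Vor_t\subset\Sup_t$. Thus $b(t)-|x(t)|$ has a local minimum at $t_1$. The velocity vanishes at $(t_1,x_1)$ by continuity from the outside, so $b'(t_1)=0$.
\end{proof}

\begin{lemma}[Hyperbolic barriers]\label{L:HYPERBOLA}
Let $T\ge0$ and $t_0<\tau_*$. Set $k_0=k(t_0)$ if $t_0>T$, and $k_0=0$ otherwise. Then for $t\ge T$,
\begin{equation}\label{E:HYPERBOLA}
\Rad(t)^2-(t-t_0)^2\le\max\big\{k_0^2,\ \Rad(T)^2-(T-t_0)^2\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=t-t_0$ and $w(z)=\sqrt{1+z^2}-1$. Then $w''>0$, $|w'|\le\min\{1,|z|\}$, and $0\le w\le zw'$. Since $t_0<\tau_*$, there is a $\gamma\in(0,1)$ with $\Rad(t)\le z-\gamma$ for large $t$, and then $\Rad^2-z^2\le-\gamma z$. For $0<\delta<\gamma$, the function
\[
\Phi_\delta(t):=\Rad(t)^2-z^2+\delta w(z)
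\]
therefore attains a maximum $a$ on $[T,\infty)$, at some time $t_1$.

Suppose that $t_1>T$ and $a>\delta^2/4$. Define $b>0$ by $b^2=a+z^2-\delta w$. Then $b$ touches $\Rad$ from above at $t_1$, we have $(b^2)''<2$, and
\[
(2bb')^2=(2z-\delta w')^2\le4z^2-4\delta w+\delta^2<4b^2.
\]
Lemma~\ref{L:CONTACT} gives $b'(t_1)=0$, which forces $t_1=t_0$, and it then gives $a=k(t_0)^2$.

In all cases, $a\le\max\{\delta^2/4,\ \Phi_\delta(T),\ k_0^2\}$. We now let $\delta\downarrow0$.
\end{proof}

\begin{proposition}[The two possible behaviors of the edge]\label{P:EDGE}
If $\tau_*=\infty$, then for all $t\ge0$,
\begin{equation}\label{E:CONFINED}
\Rad(t)\le\Rad(0),\qquad \Rad(t)^2\le\max\{k(t)^2,\ \Rad(0)^2-t^2\}.
\end{equation}
If $\tau_*<\infty$, then there is a $C_0$ such that for large $t$,
\begin{equation}\label{E:LAYER}
t-\tau_*\le\Rad(t)\le t-\tau_*+C_0/t.
\end{equation}
\end{proposition}

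\begin{proof}
If $\tau_*=\infty$, we use \eqref{E:HYPERBOLA} with $T=0$ and any $t_0>0$. The choice $t=t_0$ gives the second bound in \eqref{E:CONFINED}. Since $k\le\Rad$, the function $M=\max\{\Rad^2,\Rad(0)^2\}$ satisfies $M(t)\le M(t_0)+(t-t_0)^2$ for all $t,t_0>0$. Hence $M$ is constant, which gives the first bound.

If $\tau_*<\infty$, we fix $T>\max\{0,\tau_*\}$ and let $t_0\uparrow\tau_*$. This gives $\Rad(t)^2\le\Rad(T)^2+(t-\tau_*)^2$, and hence the upper bound in \eqref{E:LAYER}. The lower bound follows from the monotonicity of $t-\Rad(t)$.
\end{proof}

\section{The wave zone}\label{S:WAVEZONE}

This section and the next are devoted to the following proposition.

\begin{proposition}[A quiet shell sends no signal to infinity]\label{P:KEY}
There are an integer $N$ and an $\eta_0>0$, depending only on $\Vb$ and the equation of state, with the following property. Let $\V$ be a non-constant global solution, and let $T\ge0$, $R\ge\Rad(T)$, and $0<\eta\le\eta_0$. Assume that $\Vor_T$ does not meet $\{r\ge(1-\eta)R\}$, and that
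\begin{equation}\label{E:SMALL}
\|\V(T,R\,\cdot)-\Vb\|_{H^N(\{1-\eta<r<1\})}\le\eta^N.
\end{equation}
Then $\tau_*\ge T-R+\eta R/16$.
\end{proposition}

After a translation and a dilation, we can and do assume that $T=0$ and $R=1$.

\subsection{The sharp classical lifespan theorem}

Let $U$ be the eikonal function, defined by
\[
g^{\alpha\beta}\partial_\alpha U\partial_\beta U=0,\qquad \partial_tU>0,\qquad U|_{t=0}=1-r.
\]
Define the inverse foliation density $\mu$, the null generator $L$, and the vectorfield $X$ by
\[
\mu^{-1}=-g^{0\beta}\partial_\beta U,\qquad L^\alpha=-\mu g^{\alpha\beta}\partial_\beta U,\qquad X^\alpha=-g^{0\alpha}-L^\alpha.
\]
Then $Lt=1$, $Xt=0$, $g(X,X)=1$, and $XU=\mu^{-1}$. The vectorfield $X$ is $g$-orthogonal to the spheres of constant $t$ and $U$. We set
\[
\sigma=1-U+t,\qquad \lambda_k=g(\Omega_k,X),\qquad O_k=\Omega_k-\lambda_kX,\qquad \mathscr Z=\{\sigma L,\ \mu X,\ O_1,O_2,O_3\}.
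\]

The following theorem is due to Christodoulou \cite[Theorem 13.1]{Ch} for \eqref{E:RELATIVISTIC} and to Christodoulou and Miao \cite[Theorem 17.1]{CM} for \eqref{E:CLASSICAL}. We use the normalizations of \cite[Theorem 22.1 and Appendix A]{Sp1}; see also the survey \cite{HKSW}. In \cite{Ch,CM}, the width of the shell is a free parameter in $(0,1/2]$. We state a weakened version, with a smallness threshold that is a power of the width and with only the lowest-order estimates.

\begin{theorem}[Sharp classical lifespan theorem]\label{T:LIFESPAN}
There are constants $N$, $\eta_0\le1/2$, and $C$, depending only on $\Vb$ and the equation of state, with the following property. Let $0<\eta\le\eta_0$. Consider smooth data on $\{r\ge1-\eta\}$ that are irrotational and isentropic, equal $\Vb$ for $r\ge1$, and satisfy \eqref{E:SMALL}. Then there are a $t_*\in(0,\infty]$ and a smooth irrotational isentropic solution on $\W=\{0\le t<t_*,\ 0\le U\le\eta\}$ such that:
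\begin{enumerate}
\item We have $\mu>0$. The functions $t$ and $U$ and the integral curves of $L$ identify $\W$ with $[0,t_*)\times[0,\eta]\times\mathbb S^2$. The solution equals $\Vb$ on $\{U=0\}=\{r=1+t\}$.
\item On $\W$,
\begin{equation}\label{E:GEOMETRICBOUNDS}
\begin{gathered}
(1+t)|\mathscr Z^{\le2}\Psi|\le C\eta,\\
|\mathscr Z^{\le1}(\mu-1)|+(1+t)\big|\mathscr Z^{\le1}(L^i-x^i/\sigma)\big|\le C\eta\log(e+t).
\end{gathered}
\end{equation}
\item Wherever $\mu<1/4$, we have $L\mu\le-\{C(1+t)\log(e+t)\}^{-1}$.
\item If $t_*<\infty$, then $\mu$ has infimum zero and $\nabla\Psi$ is unbounded on $\W$.
\end{enumerate}
\end{theorem}

The inner boundary of $\W$ is characteristic, so this solution coincides with our global solution on $\W$. Hence (4) shows that $t_*=\infty$. The function on the right-hand side in (3) is not integrable, and $\mu$ stays positive. We conclude that
\begin{equation}\label{E:MULOWER}
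\mu\ge1/4\quad\text{on }\W.
\end{equation}
Below we decrease $\eta_0$ when necessary.

\subsection{Estimates in flat coordinates}

We use the coordinates $(t,q,\omega)$, where $q:=1+t-r$. The coordinate vectorfields are $\partial_+$ and $\partial_q=-\partial_r$. We set
\[
Y=\{\partial_q,\ \Omega_1,\Omega_2,\Omega_3,\ (1+t)\partial_+\}.
\]
The notation $f=\OO(t^{-a})$ means that $|f|\le C(1+t)^{-a}\log^C(e+t)$ on $\W$.

\begin{lemma}[The shape of $\W$ and flat derivatives]\label{L:FLAT}
We have $\W=\{t\geq 0,\ 0\le q\le Q(t,\omega)\}$, where
\begin{equation}\label{E:SHAPE}
\eta/8\le Q\le C\log(e+t),\qquad |\Omega_kQ|\le C\log(e+t).
\end{equation}
Moreover, $L^i-\omega^i=\OO(t^{-1})$ and $|Y^{\le2}\Psi|=\OO(t^{-1})$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the algebra of functions $f$ with $|\mathscr Z^{\le1}f|=\OO(1)$. Put $l^i=L^i-x^i/\sigma$. By \eqref{E:GEOMETRICBOUNDS} and \eqref{E:MULOWER}, $\mathcal A$ contains $\mu^{\pm1}$, $\sigma/(1+t)$, $(1+t)\Psi_\alpha$, $(1+t)l^i$, and $(1+t)(X^i+x^i/\sigma)$. Since $g(L,L)=0$ and $\Omega_k^ix^i=0$, we have
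\begin{align*}
(r^2-\sigma^2)/\sigma^2&=(\bar g-g)(L,L)-2\,l\cdot x/\sigma-|l|^2,\\
\lambda_k&=(g-\bar g)(\Omega_k,X)+\Omega_k^i(X^i+x^i/\sigma).
\end{align*}
These identities first give $|r-\sigma|+|\lambda_k|\le C\eta\log(e+t)$. Thus $r$ is comparable to $1+t$, and $\mathscr Zx^i=O(1+t)$. It follows that $x^i/(1+t)$, $\omega^i$, $L^i$, and $X^i$ belong to $\mathcal A$. The same identities now show that $r-\sigma$ and $\lambda_k$ belong to $\mathcal A$. Hence so do $(1+t)(L^i-\omega^i)$ and $(1+t)(X^i+\omega^i)$, and both are bounded by $C\eta\log(e+t)$.

Any spatial vector $V$ satisfies $V=(V\cdot\omega)\partial_r+r^{-1}(\omega\times V)^k\Omega_k$. Therefore
\begin{gather*}
\Omega_k=O_k+\lambda_k\mu^{-1}(\mu X),\qquad
\partial_r=(X\cdot\omega)^{-1}\big\{X-r^{-1}(\omega\times X)^k\Omega_k\big\},\\
(1+t)\partial_+=(1+t)L-(1+t)(L^i-\omega^i)\partial_i,
\end{gather*}
where $X\cdot\omega=-1+O(\eta)$. So each member of $Y$ is a combination of members of $\mathscr Z$ with coefficients in $\mathcal A$. This gives the bound for $Y^{\le2}\Psi$.

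Applying the first two formulas to $U$, we find that $\Omega_kU=\lambda_k/\mu$ and $\partial_qU=(1+O(\eta))/\mu\in(0,8]$. Thus $U$ increases along each ray from the value $0$ at $q=0$, and $\{U=\eta\}$ is a graph $q=Q(t,\omega)$ with $Q\ge\eta/8$. Finally, $q=U+\sigma-r$ and $\Omega_kQ=-\Omega_kU/\partial_qU$, which give the other bounds in \eqref{E:SHAPE}.
\end{proof}

\subsection{The asymptotic equation}

The region $\W$ is simply connected. Let $\phi$ be the potential that vanishes for $q\le0$. We set
\[
\chi:=r\phi,\qquad A:=r\partial_q\phi=-x^i\Psi_i.
\]
By \eqref{E:GEOMETRICBOUNDS}, $A$ is bounded.

\begin{lemma}[Propagation along the sound rays]\label{L:BURGERS}
On $\W$, we have
\begin{equation}\label{E:RAYS}
\Psi_\alpha=\frac Ar\,\ell_\alpha+\OO(t^{-2}),\qquad Lq=-\frac{\kappa A}{2r}+\OO(t^{-2}),\qquad LA=\OO(t^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
We have $\phi=-\int_0^q\omega^i\Psi_i\,dq'$, so Lemma~\ref{L:FLAT} gives $|Y^{\le2}\phi|=\OO(t^{-1})$. For any function $f$,
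\[
\partial_\alpha f=\ell_\alpha\partial_qf+O\big((1+t)^{-1}|Yf|\big).
\]
This proves the first equation in \eqref{E:RAYS}. It also gives $\partial_\alpha\Psi_\beta=\ell_\alpha\ell_\beta\partial_q^2\phi+\OO(t^{-2})$. By \eqref{E:KAPPA},
\[
r\,h^{\alpha\beta}\partial_\alpha\partial_\beta\phi=\frac{\kappa A}r\,\partial_qA+\OO(t^{-2}).
\]
Since $\partial_q\chi=A-\phi$, we also have
\[
r\Box\phi=-\partial_+^2\chi-2\partial_+\partial_q\chi+r^{-2}\Delta_\omega\chi=-2\partial_+A+\OO(t^{-2}).
\]
Thus \eqref{E:WAVE} becomes
\begin{equation}\label{E:BURGERS}
\partial_+A-\frac{\kappa A}{2r}\,\partial_qA=\OO(t^{-2}).
\end{equation}

Next, $Lq=1-L^i\omega^i$, and so $\bar g(L,L)=-2Lq+\OO(t^{-2})$. On the other hand, $\bar g_{\alpha\beta}L^\beta=-\ell_\alpha+\OO(t^{-1})$, so $g(L,L)=0$ gives
\[
\bar g(L,L)=h^{\alpha\beta}\ell_\alpha\ell_\beta+\OO(t^{-2})=\kappa A/r+\OO(t^{-2}).
\]
This proves the second equation. Finally, $L-\partial_+-(Lq)\partial_q$ is a combination of the $\Omega_k$ with coefficients $\OO(t^{-2})$, and $|YA|=\OO(1)$. The third equation therefore follows from \eqref{E:BURGERS}.
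\end{proof}

\subsection{Vanishing of the radiation}

\begin{proposition}[A global solution has no rarefaction front]\label{P:NORADIATION}
On $\W$, we have $\Psi=\OO(t^{-2})$.
\end{proposition}

\begin{proof}
By \eqref{E:RAYS}, $A$ has a limit $A_\infty$ along each integral curve of $L$, and $A=A_\infty+\OO(t^{-1})$ uniformly. Put $a=-\kappa A_\infty/2$. Since $r^{-1}=(1+t)^{-1}+\OO(t^{-2})$, integrating the equation for $Lq$ gives
\begin{equation}\label{E:LAG}
q=a\log(1+t)+O(1)
\end{equation}
along the curve, again uniformly. As $q\ge0$, we must have $a\ge0$. Every point of $\W$ lies on such a curve, so
\begin{equation}\label{E:NWAVE}
\Big|\,q+\frac\kappa2A\log(1+t)\Big|\le C\quad\text{on }\W.
\end{equation}

Suppose that $a=a_0>0$ on some curve. By \eqref{E:LAG}, at each time there is a direction in which $Q\ge a_0\log(1+t)-C$. By \eqref{E:SHAPE}, the function $Q(t,\cdot)/\log(e+t)$ is Lipschitz on $\mathbb S^2$, uniformly in $t$. For large $t$, we therefore have $Q\ge\frac12a_0\log t$ on a spherical cap whose area does not depend on $t$. Consider the points over this cap with $\frac14a_0\log t\le q\le\frac12a_0\log t$. By \eqref{E:NWAVE}, they satisfy $|A|\ge a_0/(4|\kappa|)$ for large $t$. Since $|A|\le r|\Psi|$, we obtain
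\[
\int_{\{0\le q\le Q(t,\omega)\}}|\Psi|^2\,dx\ge\int_{\mathbb S^2}\int_0^{Q(t,\omega)}A^2\,dq\,d\omega\ge C^{-1}\log t.
\]
On $\W$, we have $s=\bar s$ and $|\Psi|\le C|\V-\Vb|\le C\eta$. This contradicts Lemma~\ref{L:ENERGY}.

Hence $A_\infty=0$ on every curve, and $A=\OO(t^{-1})$. The first equation in \eqref{E:RAYS} finishes the proof.
\end{proof}

\section{Unique continuation from null infinity}\label{S:INFINITY}

We continue with the proof of Prop.\,\ref{P:KEY}. Let $q_1:=\eta/16$, so that $\W$ contains $\{0\le q\le2q_1\}$. Let $Z=\{\partial_1,\partial_2,\partial_3,\Omega_1,\Omega_2,\Omega_3\}$. For $r\ge1$, derivatives with respect to $Z$ are equivalent to derivatives with respect to $\{\partial_q,\Omega_k\}$, which are the standard derivatives on $\RR\times\mathbb S^2$.

\subsection{Decay to infinite order}

\begin{lemma}[Rapid decay]\label{L:RAPID}
On $\{0\le q\le q_1\}$, every derivative of $\phi$ with respect to $\partial_t$ and $Z$ is $O(t^{-M})$ for every $M$, as $t\to\infty$.
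\end{lemma}

\begin{proof}
\noindent$\bullet$ \textbf{Bounds at all orders}. We interpolate on $[0,2q_1]\times\mathbb S^2$ between Prop.\,\ref{P:NORADIATION} and Lemma~\ref{L:FLAT} to obtain
\begin{equation}\label{E:INTEGRABLE}
|Z^{\le1}\Psi|\le Ct^{-4/3}.
\end{equation}
For large $t$, let $D_t=\{0\le q\le q_1+t^{-1/4}\}$ and $E_j(t)=\|\,|Z^{\le j}\Psi|\,\|_{L^2(D_t)}$. The inner boundary of $D_t$ moves outward with speed $1+\frac14t^{-5/4}$. By \eqref{E:INTEGRABLE}, it is spacelike for $g$, and it contributes with a favorable sign to energy estimates.

We commute \eqref{E:WAVE} with a product $Z^I$ of at most $j$ vectorfields. Since $h^{00}=0$, the function $g^{\alpha\beta}\partial_\alpha\partial_\beta Z^I\phi$ is a sum of terms $Z^{I_1}(h(\Psi))\,Z^{I_2}\Psi$ with $|I_1|,|I_2|\le j$ and $|I_1|+|I_2|\le j+1$. Moser's inequalities on $[0,q_1+t^{-1/4}]\times\mathbb S^2$ bound these terms in $L^2(D_t)$ by $C_j\|Z^{\le1}\Psi\|_{L^\infty(D_t)}E_j$. The standard energy estimate and \eqref{E:INTEGRABLE} then show that each $E_j$ is bounded.

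Because $dx=r^2\,dq\,d\omega$, Sobolev embedding gives $|Z^{\le j}\Psi|\le C_j/t$ for $0\le q\le q_1$. Interpolating with \eqref{E:INTEGRABLE}, we obtain the case $M=1/4$ of the statement
\begin{equation}\label{E:INDUCTION}
|Z^{\le j}\Psi|\le C_j\,t^{-1-M}\quad\text{on }\{0\le q\le q_1\},\ \text{ for all }j.
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Improvement of the rate}. Assume \eqref{E:INDUCTION} for some $M>0$, and let $M'=\min\{M+1,2M\}$. Integration in $q$ gives $|Z^{\le j}\chi|\le C_jt^{-M}$. We write \eqref{E:WAVE} as
\[
(\partial_t-\partial_r)\partial_+\chi=r^{-2}\Delta_\omega\chi+r\,h^{\alpha\beta}\partial_\alpha\Psi_\beta.
\]
The right-hand side and all of its derivatives with respect to $\partial_r$ and $\Omega_k$ are $O(t^{-1-M'})$. These vectorfields commute with $\partial_t\pm\partial_r$. We integrate along incoming rays from $\{q=0\}$, over a bounded length, to get $|Z^{\le j}\partial_+\chi|\le C_jt^{-1-M'}$. We then integrate along outgoing rays from infinity, where $Z^{\le j}\chi$ tends to zero, to get $|Z^{\le j}\chi|\le C_jt^{-M'}$. Since $\Psi=d(\chi/r)$, this proves \eqref{E:INDUCTION} with $M'$ in place of $M$.

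By iteration, \eqref{E:INDUCTION} holds for every $M$. Time derivatives of $\Psi$ are expressed through spatial ones by $d\Psi=0$ and \eqref{E:WAVE}.
\end{proof}

\subsection{Proof of Prop.\,\ref{P:KEY}}

We must show that $q_*:=1+\tau_*\ge q_1$. Suppose that $q_*<q_1$.

We use the coordinates $(q,y,\omega)$ with $y=1/r$. In them,
\[
\partial_t=\partial_q,\qquad \partial_r=-\partial_q-y^2\partial_y,\qquad
r^3\Box\phi=P_0\chi:=2\partial_q\partial_y\chi+\partial_y(y^2\partial_y\chi)+\Delta_\omega\chi,
\]
and the vectorfields $\partial_\alpha$ are smooth across $y=0$. We extend $\chi$ and $\Psi$ by zero to $y\le0$. By Lemma~\ref{L:RAPID}, the extensions are smooth for $q<q_1$ and $|y|$ small, and they vanish to infinite order at $y=0$. Equation \eqref{E:WAVE} becomes
\[
P\chi:=P_0\chi+y^{-3}h^{\alpha\beta}(\Psi)\partial_\alpha\partial_\beta(y\chi)=0.
\]
The operator $P$ has smooth real coefficients, and it agrees with $P_0$ to infinite order at $y=0$.

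Choose points $x_t\in\Sup_t$ with $|x_t|=\Rad(t)$. Along a sequence of times tending to infinity, they converge to a point $z_0=(q_*,0,\omega_*)$. Hence $z_0\in\operatorname{supp}\chi$. By \eqref{E:LAYER}, there is a $C_1>0$ such that near $z_0$,
\[
\operatorname{supp}\chi\subset\{a\ge0,\ y\ge0\},\qquad a:=q-q_*+C_1y.
\]
Thus $\chi$ vanishes where $f:=-(a+y+ay)$ is positive.

We now check the hypotheses of Theorem~\ref{T:HORMANDER}, for which we can use the symbol $\mathsf p=2\xi_q\xi_y+y^2\xi_y^2+|\xi_\omega|^2$ of $P_0$. At $z_0$, we have $\mathsf p(df)=2(1+C_1)\ne0$ and
\[
H_{\mathsf p}q=2\xi_y,\qquad H_{\mathsf p}y=2\xi_q,\qquad H_{\mathsf p}^2q=H_{\mathsf p}^2y=0.
\]
The condition $H_{\mathsf p}f=0$ means that $H_{\mathsf p}a=-H_{\mathsf p}y$, that is, $\xi_y=-(1+C_1)\xi_q$. In that case,
\[
H_{\mathsf p}^2f=-2(H_{\mathsf p}a)(H_{\mathsf p}y)=8\xi_q^2.
\]
If $\xi_q=0$, then $\xi_y=0$, and $\mathsf p=0$ forces $\xi=0$. So Theorem~\ref{T:HORMANDER} applies, and $\chi$ vanishes near $z_0$. This contradiction proves Prop.\,\ref{P:KEY}. \hfill$\qed$

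\section{Proofs of the main results}\label{S:PROOFS}

\subsection{Proof of Theorem~\ref{T:SUBSONIC}}

Let $T=t_0+1$ and $R=\Rad(t_0)+1\ge\Rad(T)$. A particle on the sphere $\{r=R\}$ at time $T$ has been at rest since time $t_0$, when it lay outside $\Sup_{t_0}$. By Lemma~\ref{L:TRANSPORT}, $k(T)<R$. Moreover, $\V(T)-\Vb$ vanishes to infinite order on this sphere, so \eqref{E:SMALL} holds for all small $\eta$. Prop.\,\ref{P:KEY} gives
\[
\tau_*>T-R=t_0-\Rad(t_0).
\]
Hence there are $T'\ge t_0+1$ and $\beta\in(0,1)$ with $\Rad(T')\le\Rad(t_0)+\beta(T'-t_0)$. If $\Rad(t)-\beta t$ exceeded its value at $t_0$ somewhere in $[t_0,T']$, it would have an interior maximum. A line of slope $\beta$ would then touch $\Rad$ from above, contrary to Lemma~\ref{L:CONTACT}. \hfill$\qed$

\subsection{Proof of Theorem~\ref{T:BREAKDOWN}}

Suppose that the solution is global. We write $m=m(\eta)$, and we claim that for small $\eta$,
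\begin{equation}\label{E:LOCAL}
|\V-\Vb|+|\nabla\V|\le Cm\quad\text{on }\{0\le t\le1,\ r\ge R-\eta+t\},
\end{equation}
with $C$ independent of $\eta$. To see this, we extend the restriction of $\mathring\V-\Vb$ to $\{r>R-\eta\}$ to all of $\RR^3$, with $H^3$ norm at most $Cm$. The solution with these data exists on $[0,1]$ and stays within $Cm$ of $\Vb$ in $C^1$. It agrees with $\V$ where $r\ge R-\eta+(1+Cm)t$. The remaining layer has thickness at most $Cm$, and $\nabla\V$ and $\nabla^2\V$ are bounded for $t\le1$. This proves \eqref{E:LOCAL}.

Near $\Vb$, both systems imply that, up to errors of size $O(|\V-\Vb||\nabla\V|)$,
\[
\partial_tp+\zeta\operatorname{div}v=0,\qquad \zeta\partial_tv+\nabla p=0.
\]
For $\nu\in\mathbb S^2$, let $\operatorname{div}_\nu$ denote the divergence along the planes orthogonal to $\nu$. In the region \eqref{E:LOCAL},
\[
(\partial_t+\nu\cdot\nabla)(p+\zeta v\cdot\nu)=-\zeta\operatorname{div}_\nu v+O(m^2),
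\]
and the error is supported in a fixed ball. Therefore
\[
F(t):=\int_{x\cdot\nu>R-\eta+t}(p-\bar p+\zeta v\cdot\nu)\,dx\qquad\text{satisfies}\qquad |F'(t)|\le Cm^2.
\]
By Theorem~\ref{T:SUBSONIC}, $\Rad(t)\le R+\beta t$ for $t\le1$. For $\eta<1-\beta$, this gives $F(1)=0$, and so $|F(0)|\le Cm^2$. Thus $I(\eta)\le Cm(\eta)^2$ for all small $\eta$, contrary to the hypothesis. \hfill$\qed$

\subsection{Proof of Corollary~\ref{C:CLASSES}}

\noindent$\bullet$ \textbf{Proof of (1)}. Let $f=\mathring p-\bar p$. Let $\alpha=\alpha(\eta)>0$ be the maximum of $|f|$ on $\{r\ge R-\eta\}$, attained at $x_*$. We interpolate between $C^0$ and a high $C^j$ norm on this set to obtain $\|f\|_{C^3}\le C\alpha^{9/10}$, uniformly for small $\eta$. Hence $m(\eta)\le C\alpha^{9/10}$.

Let $\nu=x_*/|x_*|$. Then $|f|\ge\alpha/2$ on a half-ball with center $x_*$ and radius $C^{-1}\alpha^{1/10}$ that lies in $\{x\cdot\nu\geq R-\eta\}$. Since $f$ has one sign, $I(\eta)\ge C^{-1}\alpha^{13/10}$. Thus $I/m^2\ge C^{-1}\alpha^{-1/2}\to\infty$, and Theorem~\ref{T:BREAKDOWN} applies.

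\medskip
\noindent$\bullet$ \textbf{Proof of (2)}. Suppose that the solution is global. It is spherically symmetric, and $\Vor_t=\emptyset$. Since $\Rad$ is positive and $1$-Lipschitz, there is a $t_1>0$ at which $\beta:=\Rad'(t_1)$ exists and exceeds $-1$. By Theorem~\ref{T:SUBSONIC}, $\beta<1$.

For large $\Lambda$, let $t_\Lambda$ maximize $\Rad(t)-\beta t-\Lambda(t-t_1)^2$. Then $t_\Lambda\to t_1$ and $\Lambda(t_\Lambda-t_1)^2\le o(|t_\Lambda-t_1|)$ as $\Lambda\to\infty$. So for large $\Lambda$, a parabola $b$ touches $\Rad$ from above at $t_\Lambda$, with $|b'(t_\Lambda)|<1$.

Near the contact point, the radial potential $\phi(t,r)$ solves \eqref{E:WAVE}, which is a linear strictly hyperbolic equation in two variables, and it vanishes for $r>b(t)$. In two variables, the Cauchy problem has a unique solution for any non-characteristic curve, as one sees by exchanging the roles of time and space. Hence $\phi$ vanishes near the contact point, which is a contradiction. \hfill$\qed$

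\subsection{Proof of Theorem~\ref{T:CONFINEMENT}}

We can assume that $\V$ is non-constant. It suffices to show that $\tau_*=\infty$ for every choice of origin. Indeed, \eqref{E:CONFINED} then gives (2). It also gives (1), because the convex hull of a compact set is the intersection of the closed balls containing it. If $\Vor_t=\emptyset$, then (2) contradicts the positivity of $\Rad$ for $t\geq\Rad(0)$, which proves (3).

Suppose that $\tau_*<\infty$. Let $C_0$ be as in \eqref{E:LAYER}, fix $K>16C_0$, and for large $t$ set
\[
D_t:=\{r\ge t-\tau_*-K/t\}.
\]
Every point of $D_t\cap\Sup_t$ lies within distance $C/t$ of the sphere $\{r=\Rad(t)\}$, on which $\V-\Vb$ vanishes to infinite order. Taylor's theorem and \eqref{E:GROWTH} give
\begin{equation}\label{E:THIN}
|\V-\Vb|\le Ct^{-2-\gamma},\qquad |\nabla\V|\le Ct^{-1-\gamma}\quad\text{on }D_t.
\end{equation}

The boundary of $D_t$ moves outward with speed $1+K/t^2$. For large $t$, this exceeds every characteristic speed on $D_t$. The standard energy estimate for symmetric hyperbolic systems therefore bounds the growth rate of $\|\V-\Vb\|_{H^i(D_t)}$ by $C_i\|\V-\Vb\|_{C^1(D_t)}$, which is integrable by \eqref{E:THIN}. The constants are uniform, since $D_t$ is the exterior of a large ball. Hence all derivatives of $\V$ are bounded on $D_t$. A second application of Taylor's theorem gives
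\begin{equation}\label{E:VERYSMALL}
|\nabla^i(\V-\Vb)|\le C_{i,M}\,t^{-M}\quad\text{on }D_t,\ \text{ for all }i,M.
\end{equation}

Next, we show that $\Vor_T\cap D_T=\emptyset$ for large $T$. Particles in $D_t$ have speed less than $1/2$. A particle in $D_T$, followed backward for unit time, thus remains in $D_t$. At time $T-1$, it satisfies
\[
r\ge T-\tau_*-K/T-\tfrac12>\Rad(T-1).
\]
By Lemma~\ref{L:TRANSPORT}, it does not belong to $\Vor_T$.

We now take $R=\Rad(T)$ and $\eta=K/(TR)$. By \eqref{E:LAYER}, the set $\{r\ge(1-\eta)R\}$ lies in $D_T$, and $\eta$ is comparable to $T^{-2}$. For large $T$, \eqref{E:VERYSMALL} implies \eqref{E:SMALL}. Prop.\,\ref{P:KEY} and \eqref{E:LAYER} then give
\[
\tau_*\ge T-\Rad(T)+\frac K{16T}\ge\tau_*+\frac{K-16C_0}{16T}>\tau_*.
\]
This contradiction completes the proof. \hfill$\qed$

\end{document}
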